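\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{con}[thm]{Convention}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{obs}[thm]{Observation}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\saut}{SAut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\FR}{FR}
\newcommand{\auts}{\aut_{\mathfrak{S}}}
\newcommand{\outs}{\out_{\mathfrak{S}}}
\newcommand{\frs}{\FR_{\mathfrak{S}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nie}{\mathcal{N}}

\begin{document}

\title{Property (T) for the Group of Pure Symmetric Automorphisms of a Free Product with Large Free Rank}
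\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G=G_1\ast\dots\ast G_n\ast F_k$ be a finitely generated free product with $k\ge22$.
We show that the group of automorphisms of $G$ which restrict to a conjugation on each $G_j$ has Kazhdan's property (T), whatever the factors $G_j$ are and however many there are.
Hence, for a Grushko decomposition, $\aut(G)$ and $\out(G)$ have property (T) if and only if every $\out(G_j)$ does.
The same method gives a non-abelian analogue of the theorem of Ershov and Jaikin-Zapirain on universal lattices.
From it we deduce that the groups $\saut(F_r)$, $r\ge44$, have generating sets of bounded size with a uniform Kazhdan constant.
\end{abstract}

\section*{Introduction}

Kazhdan's property (T) is one of the basic rigidity properties of a group.
A group with this property has a fixed point in every isometric action on a tree or a Hilbert space, its finite index subgroups have finite abelianisation, and its finite Schreier graphs are expanders.

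In 2019, M. Kaluba, P. Nowak and N. Ozawa \cite{KNO} showed by a computer calculation that $\aut(F_5)$ has property (T).
M. Kaluba, D. Kielak and P. Nowak \cite{KKN} extended this to $\aut(F_k)$ for $k\ge6$, with explicit spectral gaps, and M. Nitsche \cite{Nitsche} settled the case $k=4$.
In 2026, F. Fournier-Facio, R. Sauer and E. Schesler \cite{FSS} derived the property for all sufficiently large $k$ from a general criterion.

Less is known for a free product $G=G_1\ast\dots\ast G_n\ast F_k$.
Presentations of $\aut(G)$ go back to D. I. Fouxe-Rabinovitch \cite{FR} and N. D. Gilbert \cite{Gilbert}.
H. Iveson \cite{Iveson} gave a short presentation for the group of pure symmetric outer automorphisms when $k=0$, and singled out the splittings with $k>0$ as the next case to understand.
Regarding rigidity, O. Varghese \cite{Varghese} showed that automorphism groups of universal Coxeter groups do not have property (T).
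N. Leder \cite{Leder} and N. Andrew \cite{Andrew} studied when $\aut(G)$ has a fixed point on every tree.
Q. Chen, Q. Zhang and D. Zhao \cite{CZZ} obtained fixed points on CAT(0) spaces whose dimension is bounded in terms of the splitting.
To our knowledge, property (T) has not been established for $\aut(G)$ for any non-trivial free product $G$ other than a free group.

\subsection*{Main Results}

Write $\mathfrak S$ for a splitting $G_1\ast\dots\ast G_n\ast F_k$ of $G$.
Let $\auts(G)$ be the group of automorphisms preserving the conjugacy class of each $G_j$, and $\outs(G)$ its image in $\out(G)$.
The \emph{Fouxe-Rabinovitch group} $\frs(G)$ consists of the automorphisms which agree on each $G_j$ with some inner automorphism of $G$.
No condition is placed on $F_k$.

\begin{restatable*}{thm}{mainthm}\label{thm main}
Let $G=G_1\ast\dots\ast G_n\ast F_k$, where each $G_j$ is non-trivial and finitely generated, and $k\ge22$.
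Then $\frs(G)$ has property (T). Moreover, the following are equivalent:
\begin{enumerate}
\item $\auts(G)$ has property (T);
\item $\outs(G)$ has property (T);
\item $\out(G_j)$ has property (T) for every $j$.
\end{enumerate}
\end{restatable*}

The bound on $k$ depends neither on $n$ nor on the factors, which may be freely decomposable or infinite cyclic and need not be finitely presented.

\begin{restatable*}{cor}{maincor}\label{cor main}
Let $G$ be a finitely generated group whose Grushko decomposition $G_1\ast\dots\ast G_n\ast F_k$ has $k\ge22$.
Then each of $\aut(G)$ and $\out(G)$ has property (T) if and only if every $\out(G_j)$ has property (T).
In particular, both have property (T) when the $G_j$ are finite.
\end{restatable*}

Some lower bound on $k$ is necessary.
For $n\ge3$ and $k\le3$ the group $\outs(G)$ never has property (T) (Proposition \ref{prop small}).
We do not expect $22$ to be optimal, and we leave the range $4\le k\le21$ open.

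Our second result concerns Nielsen moves with coefficients.
M. Ershov and A. Jaikin-Zapirain \cite{EJ} proved that the elementary matrix group $EL_k(R)$ has property (T) for every finitely generated unital ring $R$ and every $k\ge3$.
This is a statement about row operations on tuples from an abelian group with finitely many endomorphisms.
For large $k$, we show that the group need not be abelian.

\begin{restatable*}{thm}{operatorthm}\label{thm operators}
Let $k\ge44$ and $d\ge1$. There is a group $E_{k,d}$ with property (T), together with a finite generating set, such that the following holds.
For every group $N$ and all endomorphisms $\alpha_1,\dots,\alpha_d$ of $N$, the group $E_{k,d}$ acts on the set of tuples $(g_1,\dots,g_k)\in N^k$, with its generators acting as the moves
\[g_i\mapsto g_i\,\alpha_l(g_j)^{\pm1},\qquad g_i\mapsto \alpha_l(g_j)^{\pm1}g_i\qquad(i\ne j,\ 0\le l\le d),\]
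where $\alpha_0$ is the identity.
\end{restatable*}

Without the endomorphisms these are the moves of the product replacement algorithm, whose link with property (T) was found by A. Lubotzky and I. Pak \cite{LP}.
If $N$ is a normal subgroup of a finite $d$-generated group and the $\alpha_l$ are the conjugations by the generators, we obtain Andrews--Curtis graphs of the kind studied by A. Borovik, E. Khukhro and A. Myasnikov \cite{BKM}.
By the theorem, for fixed $d$ and $k\ge44$ the connected components of all these graphs form a family of expanders.
The theorem also has a consequence for free groups themselves.

\begin{restatable*}{cor}{uniformcor}\label{cor uniform}
The group $E_{44,2}$ surjects onto $\saut(F_{44m})$ for every $m\ge1$.
Moreover, there are constants $C$ and $\kappa>0$ such that for every $r\ge44$, the group $\saut(F_r)$ has a generating set of size at most $C$ with Kazhdan constant at least $\kappa$.
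\end{restatable*}

By comparison, the generating sets in \cite{KKN} have $4r(r-1)$ elements, and the Kazhdan constants obtained there are of order $r^{-1/2}$.

\subsection*{Methods and Techniques}

Our one deep input is the spectral gap for $H=\saut(F_k)$ from \cite{KKN}.
Its proof is computer-assisted; no further computer calculation is used here.
We start with an $H$-invariant vector and average it over exponentially many automorphisms.
The average is $H$-invariant up to an error which is exponentially small in $k$, whereas applying the spectral gap costs only a factor of order $\sqrt k$.

The source of the exponential decay is that multiplying two free generators by an element $a$ is conjugate, under $H$, to multiplying only one of them by $a$.
Relations of this kind underlie the proof by E. Formanek and C. Procesi \cite{FP} that $\aut(F_k)$ is not linear.
In Section \ref{section transvections} we use them to get an estimate which holds uniformly over all subgroups of $G_1\ast\dots\ast G_n$.

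In Section \ref{section angles} we give a criterion for two subgroups with property (T) to generate a third.
It belongs to the tradition of the angle criteria of J. Dymara and T. Januszkiewicz \cite{DJ} and of \cite{EJ}, and is close in spirit to M. Mimura's method of combining fixed points of two subgroups \cite{Mimura}.
Since our estimates are uniform, the criterion can be applied any number of times without loss.
This is why the bound on $k$ is absolute.

Section \ref{section main} treats partial conjugations and proves Theorem \ref{thm main}.
One step there shows that $F_k\rtimes\saut(F_k)$ has property (T).
We believe this group has also been treated, by computer, by M. Marcinkowski and P. Mizerka in work on the product replacement algorithm with an accumulator, and we claim no novelty for that special case.
Section \ref{section operators} proves Theorem \ref{thm operators}.
The passage from it to Corollary \ref{cor uniform} imitates M. Kassabov's use of matrix rings \cite{Kassabov}.

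\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}

\subsection{Automorphisms of a Free Product}

Let $G=G_1\ast\dots\ast G_n\ast F$, where each $G_j$ is non-trivial and $F=F_k$ has basis $x_1,\dots,x_k$.
Put $A=G_1\ast\dots\ast G_n$ and $[k]=\{1,\dots,k\}$.
Automorphisms are composed as functions, from right to left.
We regard $\aut(F)$ as the subgroup of $\aut(G)$ which preserves $F$ and fixes $A$ pointwise.

Since each $G_j$ is its own normaliser in $G$, there is an exact sequence
\begin{equation}\label{eq exact}
1\to\frs(G)\to\auts(G)\to\prod_{j=1}^n\out(G_j)\to1,
\end{equation}
and the surjection factors through $\outs(G)$.

\begin{notation}
Let $C_i$ be the subgroup generated by $A$ and the $x_j$ with $j\ne i$.
For $g\in C_i$ we define the \emph{transvections}
\[\rho_i(g):x_i\mapsto x_ig,\qquad \lambda_i(g):x_i\mapsto g^{-1}x_i,\]
both fixing $C_i$ pointwise.
For $g$ in $F$ or in one of the factor groups, the \emph{partial conjugation} $\gamma_j(g)$ sends each $y\in G_j$ to $g^{-1}yg$, and fixes $F$ and the other factor groups pointwise.
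The maps $\rho_i$, $\lambda_i$ and $\gamma_j|_F$ are homomorphisms.

We write $\Nie$ for the set of $4k(k-1)$ \emph{Nielsen automorphisms} $\rho_i(x_j)^{\pm1}$, $\lambda_i(x_j)^{\pm1}$.
It generates the index two subgroup $H=\saut(F)$ of $\aut(F)$.
\end{notation}

The following relations are checked on generators:
\begin{align}
\varphi\,\rho_i(g)\,\varphi^{-1}&=\rho_i(\varphi(g))&&\text{if }\varphi(x_i)=x_i\text{ and }\varphi(C_i)=C_i,\label{eq natural}\\
h\,\gamma_j(g)\,h^{-1}&=\gamma_j(h(g))&&\text{if }h\in H\text{ and }g\in F,\label{eq push}\\
\rho_i(x_j)\,\rho_i(a)\rho_j(a)\,\rho_i(x_j)^{-1}&=\rho_j(a)&&\text{if }i\ne j\text{ and }a\in A.\label{eq diagonal}
\end{align}

\begin{defn}
For a subgroup $B\le A$ and a subset $I\subseteq[k]$, set
\[\Lambda(B)=\langle H,\rho_1(B)\rangle,\qquad K_I(B)=\prod_{i\in I}\rho_i(B)\cong B^{|I|}.\]
\end{defn}

\begin{obs}\label{obs conjugacy}
Let $k\ge3$. The group $H$ contains every signed permutation of the basis which has determinant $1$.
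Hence for $a\in A$, all the $\rho_i(a)$ and $\lambda_i(a)$ are conjugate under $H$, and $K_I(B)$ is conjugate to $K_{I'}(B)$ under $H$ whenever $|I|=|I'|$.
In particular $K_I(B)\le\Lambda(B)$.
Also, $H$ is transitive on the primitive elements of $F$.
\end{obs}

\subsection{Property (T)}

By a representation we always mean a unitary representation on a Hilbert space $V$.
For a subgroup $K$, we write $V^K$ for the space of $K$-invariant vectors and $P_K$ for the orthogonal projection onto it.
If $K'$ normalises $K$, then $P_K$ commutes with $K'$ and $P_KP_{K'}=P_{K'}P_K=P_{KK'}$.
If $hu=u$, then $\|P_{hKh^{-1}}u\|=\|P_Ku\|$.

\begin{defn}
A group $\Gamma$ has \emph{property (T)} if there are a finite set $S\subseteq\Gamma$ and a \emph{Kazhdan constant} $\kappa>0$ such that
\begin{equation}\label{eq T}
\kappa\,\|v-P_\Gamma v\|\le\max_{s\in S}\|sv-v\|
\end{equation}
for every vector $v$ in every representation of $\Gamma$.
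\end{defn}

The property passes to quotients and to extensions, and is shared by a group and its finite index subgroups \cite[Chapter 1]{BHV}.

\begin{obs}\label{obs reduce}
If $L\le\Gamma$ has property (T), then it is enough to prove an inequality of the form \eqref{eq T} for $v\in V^L$.
For general $v$, one adds a Kazhdan set for $L$ to $S$; this controls $\|v-P_Lv\|$, and $v$ may then be replaced by $P_Lv$.
\end{obs}

\subsection{Key Theorems}

We quote the following only in the range in which we need it.

\begin{thm}[Kaluba--Kielak--Nowak {\cite[Section 5]{KKN}}]\label{thm KKN}
Let $k\ge22$. For every vector $v$ in a representation of $H=\saut(F_k)$,
\[\frac12\sum_{s\in\Nie}\|sv-v\|^2\ \ge\ \frac{0.138\,(k-2)}{3}\,\|v-P_Hv\|^2.\]
\end{thm}

Since $2k(k-1)\le49k\cdot0.046(k-2)$ for $k\ge22$, this gives
\begin{equation}\label{eq KKN}
\|v-P_Hv\|\le7\sqrt k\,\max_{s\in\Nie}\|sv-v\|.
\end{equation}

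\begin{thm}[Fouxe-Rabinovitch \cite{FR}; see also \cite{Gilbert}]\label{thm FR}
Suppose that each $G_j$ is freely indecomposable and not infinite cyclic.
Then $\auts(G)$ is generated by $\aut(F)$, the transvections $\rho_i(a)$ and $\lambda_i(a)$ with $a\in A$, the partial conjugations, and the group $\Phi=\prod_j\aut(G_j)$ of factor automorphisms.
\end{thm}

\begin{cor}\label{cor generators}
Let $k\ge1$, and let the non-trivial groups $G_j$ be arbitrary.
Then $\frs(G)$ is generated by $\aut(F)$, $\rho_1(A)$ and $\gamma_1(F),\dots,\gamma_n(F)$.
\end{cor}

\begin{proof}
Let $\Gamma\le\frs(G)$ be the group these generate. It contains all $\rho_i(a)$ and $\lambda_i(a)$.
For $a\in G_l$ put $t=\lambda_1(a^{-1})$. Then
\[t\,\gamma_j(x_1)\,t^{-1}=
\begin{cases}
\gamma_j(a)\gamma_j(x_1)&\text{if }l\ne j,\\
\gamma_j(x_1)\gamma_j(a)\lambda_1(a)\rho_1(a)&\text{if }l=j.
\end{cases}\]
So $\Gamma$ contains every partial conjugation, and in particular contains $\Phi\cap\frs(G)=\prod_j\operatorname{Inn}(G_j)$.
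It is normalised by $\Phi$.
Under the hypothesis of Theorem \ref{thm FR} we therefore have $\auts(G)=\Gamma\Phi$, and $\frs(G)=\Gamma$.

In general, replace each $G_j$ by $G_j^+=G_j\times\Z/2$.
The resulting free product $G^+$ satisfies the hypothesis of Theorem \ref{thm FR}.
Given $\varphi\in\frs(G)$, choose elements $g_j\in G$ by which $\varphi$ conjugates $G_j$, and extend $\varphi$ to an endomorphism $\varphi^+$ of $G^+$ which conjugates $G_j^+$ by $g_j$.
Do the same for $\varphi^{-1}$.
Either composite of the two extensions fixes $G$, and conjugates $G_j^+$ by an element of $G$ centralising $G_j$.
Such an element lies in the centre of $G_j$, so both composites are the identity.
Thus $\varphi^+$ lies in the Fouxe-Rabinovitch group of $G^+$, and is a product of the listed generators for $G^+$.
These descend through the retraction $G^+\to G$ to the listed generators for $G$, and $\varphi^+$ descends to $\varphi$.
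\end{proof}

\section{Estimates in Unitary Representations}\label{section angles}

\subsection{Joining Two Subgroups}

\begin{lemma}\label{lemma spectral}
Let $D$ be a bounded positive operator on a Hilbert space, and let $\delta>0$.
If $\|Du\|^2\ge\delta\langle Du,u\rangle$ for all $u$, then $\langle Du,u\rangle\ge\delta\|u\|^2$ for all $u\perp\ker D$.
\end{lemma}

\begin{proof}
The operator $D^2-\delta D$ is positive, so the spectrum of $D$ misses the interval $(0,\delta)$.
Now apply the spectral theorem.
\end{proof}

\begin{defn}
For subgroups $L,K\le\Gamma$, let $\theta(\Gamma;L,K)$ be the least $\theta\ge0$ such that $\|P_Ku\|^2\le\theta\|u\|^2$ for every representation $V$ of $\Gamma$ and every $u\in V^L$ orthogonal to $V^\Gamma$.
\end{defn}

This number does not increase when $K$ is enlarged.
Splitting off $P_\Gamma u$, we see that every $u\in V^L$ satisfies
\begin{equation}\label{eq theta}
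\|P_Ku\|^2\le\|P_\Gamma u\|^2+\theta(\Gamma;L,K)\|u\|^2.
\end{equation}

\begin{prop}\label{prop join}
Let $\Gamma=\langle\Gamma_1,\Gamma_2\rangle$ and $L\le\Gamma_1\cap\Gamma_2$.
Let $K_1\le\Gamma_1$ and $K_2\le\Gamma_2$, where $K_2$ normalises $K_1$, and suppose that
\[\theta:=\theta(\Gamma_1;L,K_1)+\theta(\Gamma_2;L,K_2)<1.\]
\begin{enumerate}
\item In any representation $V$ of $\Gamma$, if $u_1\in V^{\Gamma_1}$ and $u_2\in V^{\Gamma_2}$ are orthogonal to $V^\Gamma$, then $|\langle u_1,u_2\rangle|\le\theta\|u_1\|\|u_2\|$.
\item If $\Gamma_1$ and $\Gamma_2$ have property (T), then so does $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $V^\Gamma=0$.
Let $u_i\in V^{\Gamma_i}$ and put $w=u_1-u_2\in V^L$.
The projections $P_{K_1}$ and $P_{K_2}$ commute and $P_{K_i}u_i=u_i$, so $(1-P_{K_1})(1-P_{K_2})w=0$.
Taking the inner product with $w$ and using \eqref{eq theta}, we obtain
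\[\|w\|^2\le\|P_{K_1}w\|^2+\|P_{K_2}w\|^2\le\|P_{\Gamma_1}w\|^2+\|P_{\Gamma_2}w\|^2+\theta\|w\|^2.\]
Define $X:V^{\Gamma_1}\oplus V^{\Gamma_2}\to V$ by $X(u_1,u_2)=u_1-u_2$.
Its adjoint is $X^*w=(P_{\Gamma_1}w,-P_{\Gamma_2}w)$, so we have shown that $\|X^*Xy\|^2\ge(1-\theta)\langle X^*Xy,y\rangle$ for all $y$.
Since $V^\Gamma=0$, the map $X$ is injective.
Lemma \ref{lemma spectral} now gives
\begin{equation}\label{eq angle}
\|u_1-u_2\|^2\ge(1-\theta)\left(\|u_1\|^2+\|u_2\|^2\right).
\end{equation}
For unit vectors this says that $\operatorname{Re}\langle u_1,u_2\rangle\le\theta$, which proves part 1.

For part 2, let $v\in V$ and apply \eqref{eq angle} with $u_i=P_{\Gamma_i}v$. Then
\[\|v\|\le\|v-u_1\|+(1-\theta)^{-1/2}\left(\|v-u_1\|+\|v-u_2\|\right).\]
So the union of Kazhdan sets for $\Gamma_1$ and $\Gamma_2$ is a Kazhdan set for $\Gamma$.
\end{proof}

\subsection{Almost Invariant Averages}

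\begin{con}
From now on, except in Section \ref{subsection small}, we assume that $k\ge22$. We put $\eta=1/300$.
\end{con}

\begin{lemma}\label{lemma average}
Let $V$ be a representation of $H$, and let $u\in V^H$ and $w\in V$.
Suppose that each $s\in\Nie$ fixes a vector $w_s$ with
\[\|w-w_s\|^2\le\frac{3}{2^k-1}\|u-w\|^2.\]
Then $\|P_H(u-w)\|^2\ge(1-\eta)\|u-w\|^2$.
\end{lemma}

\begin{proof}
We have $\|sw-w\|\le2\|w-w_s\|$, so \eqref{eq KKN} gives
\[\|w-P_Hw\|^2\le\frac{588k}{2^k-1}\|u-w\|^2\le\eta\|u-w\|^2.\]
The left side is the squared norm of the component of $u-w$ orthogonal to $V^H$.
\end{proof}

\section{Transvections}\label{section transvections}

In this section we show that $\Lambda(B)$ has property (T) for every finitely generated $B\le A$.

\subsection{A Uniform Estimate}

\begin{prop}\label{prop uniform}
For every subgroup $B\le A$ and every $I\subseteq[k]$,
\[\theta\left(\Lambda(B);H,K_I(B)\right)\le2^{-|I|}+\eta.\]
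\end{prop}

\begin{proof}
Write $K_m=K_{[m]}(B)$ and $P_m=P_{K_m}$, so that $P_0$ is the identity.
Let $u\in V^H$, and put $d_m=\|P_{m-1}u\|^2-\|P_mu\|^2$ for $1\le m\le k$.

\smallskip\noindent\textbf{Step 1:} We claim that $d_{m+1}\le d_m/2$.
Consider the three subgroups
\[L_1=K_{m-1}\times\rho_m(B),\qquad L_2=K_{m-1}\times\rho_{m+1}(B),\]
\[L_3=K_{m-1}\times\{\rho_m(b)\rho_{m+1}(b)\mid b\in B\}.\]
Any two of them generate $K_{m+1}$, and $L_1$ and $L_2$ are normal in $K_{m+1}$.
Hence the three projections $P_{L_r}-P_{m+1}$ have pairwise orthogonal ranges, all contained in the range of $P_{m-1}-P_{m+1}$.
The automorphisms $\rho_m(x_{m+1})$ and $\rho_{m+1}(x_m)$ commute with $K_{m-1}$, so by \eqref{eq diagonal} the groups $L_r$ are conjugate under $H$.
Since $L_1=K_m$, we get $\|(P_{L_r}-P_{m+1})u\|^2=d_{m+1}$ for each $r$.
Therefore $3d_{m+1}\le d_m+d_{m+1}$, as claimed.

\smallskip\noindent\textbf{Step 2:} Put $w=P_ku$, so that $\|u-w\|^2=d_1+\dots+d_k$.
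By Step 1 we have $d_{k-1}+d_k\le\frac32d_{k-1}$ and $d_1+\dots+d_{k-2}\ge(2^{k-1}-2)d_{k-1}$. Thus
\[d_{k-1}+d_k\le\frac{3}{2^k-1}\|u-w\|^2.\]
A Nielsen automorphism $s$ involving $x_i$ and $x_j$ commutes with $K=K_{[k]-\{i,j\}}(B)$, so it fixes $w_s=P_Ku$.
As $K\le K_k$ is conjugate to $K_{k-2}$ under $H$, we have $\|w-w_s\|^2=d_{k-1}+d_k$.
So Lemma \ref{lemma average} applies to $u$ and $w$.

\smallskip\noindent\textbf{Step 3:} Let $D$ be the positive operator $P_H(1-P_k)$ on $V^H$.
Then $Du=P_H(u-w)$ and $\langle Du,u\rangle=\|u-w\|^2$, so $\ker D=V^H\cap V^{K_k}=V^{\Lambda(B)}$.
By Step 2, $\|Du\|^2\ge(1-\eta)\langle Du,u\rangle$ for all $u\in V^H$.

Now let $u$ be orthogonal to $V^{\Lambda(B)}$.
Lemma \ref{lemma spectral} gives $\|u-w\|^2\ge(1-\eta)\|u\|^2$, that is, $\|w\|^2\le\eta\|u\|^2$.
Using Step 1 once more,
\[\|P_mu\|^2=\|w\|^2+\sum_{l>m}d_l\le\|w\|^2+2^{-m}\sum_{l\ge1}d_l\le(\eta+2^{-m})\|u\|^2.\]
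The result follows by Observation \ref{obs conjugacy}.
\end{proof}

\begin{cor}\label{cor two subgroups}
Let $B_1,B_2\le A$ and $B=\langle B_1,B_2\rangle$.
\begin{enumerate}
\item In any representation of $\Lambda(B)$, if $u_1\in V^{\Lambda(B_1)}$ and $u_2\in V^{\Lambda(B_2)}$ are orthogonal to $V^{\Lambda(B)}$, then $|\langle u_1,u_2\rangle|\le\frac1{100}\|u_1\|\|u_2\|$.
\item If $\Lambda(B_1)$ and $\Lambda(B_2)$ have property (T), then so does $\Lambda(B)$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose disjoint sets $I_1,I_2\subseteq[k]$ of size $11$.
Then $K_{I_1}(B_1)$ and $K_{I_2}(B_2)$ commute, and $2(2^{-11}+\eta)<1/100$.
Apply Propositions \ref{prop uniform} and \ref{prop join} with $L=H$.
\end{proof}

\subsection{Cyclic Subgroups}

Proposition \ref{prop uniform} concerns invariance under all of $B$, and does not by itself yield a finite Kazhdan set when $B$ is infinite.
For cyclic $B$ we therefore replace the projections by finite averages.

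Fix $a\in A$ and a representation $V$ of $\Lambda(\langle a\rangle)$.
The automorphisms $\lambda_i(a)$ and $\rho_i(a)$ all commute. Define commuting operators of norm at most $1$ by
\[M_i=\tfrac13\left(1+\lambda_i(a)+\rho_i(a)\right),\qquad M_I=\prod_{i\in I}M_i.\]
For $u\in V^H$ let $\beta(u)=\|u-\rho_1(a)u\|$.
By Observation \ref{obs conjugacy}, each $\lambda_i(a)$ and $\rho_i(a)$ moves $u$ by exactly $\beta(u)$.

\begin{lemma}\label{lemma triangle}
Let $u\in V^H$, $I\subseteq[k]$ and $l\in[k]-I$, and let $z$ be $\lambda_l(a)$ or $\rho_l(a)$. Then
\[\|(1-z)M_Iu\|^2\le3\left(\tfrac59\right)^{|I|}\beta(u)^2.\]
\end{lemma}

\begin{proof}
Put $b=(1-z)u$. The left side is $\langle M_I^*M_Ib,b\rangle$, which is the expectation of $\langle tb,b\rangle$ for the random automorphism
\[t=\prod_{i\in I}\lambda_i(a^{p_i})\rho_i(a^{q_i}).\]
Here the pairs $(p_i,q_i)$ are independent, and each is the difference of two independent uniform elements of $\{(0,0),(1,0),(0,1)\}$.

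Form a graph on the vertices $-1,0,1$ with an edge labelled $x_i$ from $p_i$ to $q_i$ for each $i\in I$.
Each edge is a loop with probability $1/3$, and joins any given pair of distinct vertices with probability $2/9$.
If the graph is disconnected, then two of the three pairs are joined by no edge.
This has probability at most $3(5/9)^{|I|}$.
Since $|\langle tb,b\rangle|\le\beta(u)^2$, it remains to show that $\langle tb,b\rangle=0$ whenever the graph is connected.

Let $e=\pm1$, and let $y\in F$ be the word read along a path from $0$ to $e$.
Since $t(x_i)=a^{-p_i}x_ia^{q_i}$, we have $t(y)=ya^e$.
The word $y$ does not involve $x_l$, and $t$ fixes $x_l$. Hence
\[\rho_l(y)^{-1}\,t\,\rho_l(y)=t\,\rho_l(a)^e,\qquad\lambda_l(y)^{-1}\,t\,\lambda_l(y)=t\,\lambda_l(a)^e.\]
So $t$, $tz$ and $tz^{-1}$ are conjugate under $H$. As $u$ is $H$-invariant,
\[\langle tb,b\rangle=2\langle tu,u\rangle-\langle tzu,u\rangle-\langle tz^{-1}u,u\rangle=0.\qedhere\]
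\end{proof}

\begin{prop}\label{prop cyclic}
For every $a\in A$, the group $\Lambda(\langle a\rangle)$ has property (T).
\end{prop}

\begin{proof}
Let $u\in V^H$. Put $\beta=\beta(u)$, $w=M_{[k]}u$ and $\varepsilon=\sqrt3\,(5/9)^{(k-2)/2}$.
A Nielsen automorphism $s$ involving $x_i$ and $x_j$ fixes $w_s=M_{[k]-\{i,j\}}u$.
We have
\[w_s-w=(1-M_i)w_s+M_i(1-M_j)w_s,\]
and by Lemma \ref{lemma triangle} each summand has norm at most $\frac23\varepsilon\beta$.
So $\|sw-w\|\le\frac83\varepsilon\beta$.
By \eqref{eq KKN}, the vector $u'=P_Hw$ satisfies $\|w-u'\|\le\frac{56}3\sqrt k\,\varepsilon\beta$.

Lemma \ref{lemma triangle} also gives $\|(1-\rho_1(a))w\|\le\|(1-\rho_1(a))M_{[k]-\{1,2\}}u\|\le\varepsilon\beta$. Therefore
\[\beta(u')\le\left(1+\tfrac{112}{3}\sqrt k\right)\varepsilon\beta\le\tfrac9{10}\beta.\]
For the last inequality, the coefficient of $\beta$ decreases with $k$, and at $k=22$ it is less than $177\cdot0.0049<0.9$.
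Moreover $\|u'-u\|\le\|w-u\|\le\sum_i\|(1-M_i)u\|\le k\beta$.

Iterating the map $u\mapsto u'$ thus gives a Cauchy sequence in $V^H$.
Its limit is fixed by $\rho_1(a)$, hence by $\Lambda(\langle a\rangle)$, and lies within $10k\,\beta(u)$ of $u$.
We conclude by Theorem \ref{thm KKN} and Observation \ref{obs reduce}.
\end{proof}

\begin{thm}\label{thm Lambda}
For every finitely generated subgroup $B\le A$, the group $\Lambda(B)$ has property (T).
\end{thm}

\begin{proof}
Induct on the number of generators of $B$, using Proposition \ref{prop cyclic} and part 2 of Corollary \ref{cor two subgroups}.
\end{proof}

\section{Property (T) for $\auts(G)$}\label{section main}

\subsection{Partial Conjugations}

Let $\Pi=\langle H,\gamma_1(F),\dots,\gamma_n(F)\rangle$.
The subgroups $\gamma_j(F)$ commute with one another, so by \eqref{eq push} each is normal in $\Pi$.

\begin{lemma}\label{lemma simplex}
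Let $V$ be a representation of $\Pi$ with no non-zero $\gamma_j(F)$-invariant vector, and let $u\in V^H$.
Then $\langle\gamma_j(x_k)u,u\rangle$ is real and at most $\eta\|u\|^2$.
\end{lemma}

\begin{proof}
Let $F$ act on $V$ through $\gamma_j$.
By \eqref{eq push} and Observation \ref{obs conjugacy}, the operator $D=P_H(1-y)$ on $V^H$ is the same for all primitive $y\in F$.
Comparing $y$ with $y^{-1}$ shows that $D$ is self-adjoint.
Since $2\langle Du,u\rangle=\|yu-u\|^2$, it is positive and has trivial kernel.

Let $Y$ be the set of $2^k$ elements $x_1^{e_1}\cdots x_k^{e_k}$ with $e_i\in\{0,1\}$.
If $g,g'\in Y$ are distinct, then some letter occurs exactly once in $g^{-1}g'$, so this element is primitive.
Hence $\langle g'u,gu\rangle=\|u\|^2-\langle Du,u\rangle$. For real numbers $c_g$ with sum zero, it follows that
\[\Big\|\sum_{g\in Y}c_g\,gu\Big\|^2=\langle Du,u\rangle\sum_{g\in Y}c_g^2.\]
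Let $w$ be the average of $gu$ over $g\in Y$.
If $s\in\Nie$ moves $x_i$, let $w_s$ be the average over those $g$ with $e_i=0$; this is fixed by $s$.
The formula above gives
\[\|u-w\|^2=(1-2^{-k})\langle Du,u\rangle,\qquad\|w-w_s\|^2=2^{-k}\langle Du,u\rangle.\]
So Lemma \ref{lemma average} applies.
Since $P_H(u-w)=(1-2^{-k})Du$, it yields $\|Du\|^2\ge(1-\eta)\langle Du,u\rangle$ for all $u\in V^H$.
By Lemma \ref{lemma spectral}, $\langle Du,u\rangle\ge(1-\eta)\|u\|^2$, as required.
\end{proof}

\begin{prop}\label{prop Pi}
The group $\Pi$ has property (T). If $Z=\langle\gamma_1(x_k),\dots,\gamma_n(x_k)\rangle$, then $\theta(\Pi;H,Z)\le(1+\eta)/2$.
\end{prop}

\begin{proof}
Let $V$ be a representation of $\Pi$.
The projections $Q_j=P_{\gamma_j(F)}$ commute with $\Pi$ and with one another.
So $V$ is the orthogonal sum of $Q_1\cdots Q_nV$ and the subrepresentations $V_j=Q_1\cdots Q_{j-1}(1-Q_j)V$, and $V_j$ has no non-zero $\gamma_j(F)$-invariant vector.

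Let $u\in V^H$ be orthogonal to $V^\Pi$.
Its component $Q_1\cdots Q_nu$ is $\Pi$-invariant, hence zero. Thus $u=\sum_ju_j$ with $u_j\in V_j^H$.
By Lemma \ref{lemma simplex},
\[\|P_Zu\|^2=\sum_j\|P_Zu_j\|^2\le\sum_j\left\|\tfrac12\left(u_j+\gamma_j(x_k)u_j\right)\right\|^2\le\frac{1+\eta}2\|u\|^2\]
and
\[\sum_j\|u-\gamma_j(x_k)u\|^2\ge\sum_j\|u_j-\gamma_j(x_k)u_j\|^2\ge2(1-\eta)\|u\|^2.\]
The second inequality gives property (T), by Observation \ref{obs reduce}.
\end{proof}

\subsection{The Case $k\ge22$}

\mainthm

\begin{proof}
The groups $\Lambda(A)$ and $\Pi$ contain $H$, and have property (T) by Theorem \ref{thm Lambda} and Proposition \ref{prop Pi}. Let
\[K=\prod_{i<k}\rho_i\left(A\ast\langle x_k\rangle\right)\le\Lambda(A).\]
Each $\gamma_j(x_k)$ fixes $F$ pointwise and preserves $A\ast\langle x_k\rangle$, so $Z$ normalises $K$ by \eqref{eq natural}.
Since $K$ contains $K_{[k-1]}(A)$, Propositions \ref{prop uniform} and \ref{prop Pi} give
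\[\theta(\Lambda(A);H,K)+\theta(\Pi;H,Z)\le2^{1-k}+\eta+\frac{1+\eta}2<1.\]
By Proposition \ref{prop join}, the group $\langle\Lambda(A),\Pi\rangle$ has property (T).
It is normalised by the automorphism inverting $x_k$, so by Corollary \ref{cor generators} it has index at most two in $\frs(G)$.
Hence $\frs(G)$ has property (T).

The implications $1\Rightarrow2\Rightarrow3$ hold because property (T) passes to quotients, and $3\Rightarrow1$ follows from the exact sequence \eqref{eq exact}.
\end{proof}

\maincor

\begin{proof}
By uniqueness of the Grushko decomposition, $\aut(G)$ permutes the conjugacy classes of the $G_j$.
So $\auts(G)$ has finite index in $\aut(G)$, and $\outs(G)$ has finite index in $\out(G)$.
\end{proof}

\begin{rem}
Taking every $G_j$ to be infinite cyclic in Theorem \ref{thm main}, we find that the stabiliser in $\aut(F_{n+k})$ of the conjugacy classes of $n$ basis elements has property (T), for every $n$ and every $k\ge22$.
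\end{rem}

\subsection{The Case $k\le3$}\label{subsection small}

For comparison, we record the obstructions in small free rank.

\begin{prop}\label{prop small}
The group $\outs(G)$ does not have property (T) if $k\in\{2,3\}$, if $k=1$ and $n\ge2$, or if $k=0$ and $n\ge3$.
\end{prop}

\begin{proof}
Killing all the $G_j$ gives a surjection $\outs(G)\to\out(F_k)$.
For $k=2$ and $k=3$ the target has a finite index subgroup mapping onto $\Z$; for $k=3$ see \cite{McCool}.

Let $k=1$, and let $\chi:G\to F\cong\Z$ be the map killing the $G_j$.
The automorphisms $\varphi\in\auts(G)$ with $\chi\varphi=\chi$ form a subgroup of index two.
If $\varphi(G_j)=g_j^{-1}G_jg_j$, then $\varphi\mapsto\chi(g_1)-\chi(g_2)$ is a homomorphism from this subgroup onto $\Z$ which kills the inner automorphisms.

For $k=0$, killing $G_4,\dots,G_n$ reduces us to $n=3$.
In that case $\outs(G)$ is a non-trivial amalgam \cite[Section 4.3]{Iveson}.
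\end{proof}

\section{Nielsen Moves with Operators}\label{section operators}

Throughout this section $k\ge44$.

\subsection{The Groups $E_k(\Sigma)$}

\begin{defn}
Let $\Sigma$ be a finite subset of $A$ containing $1$.
We write $E_k(\Sigma)$ for the subgroup of $\aut(A\ast F)$ generated by the transvections $\rho_i(ax_ja^{-1})^{\pm1}$ and $\lambda_i(ax_ja^{-1})^{\pm1}$, where $a\in\Sigma$ and $i\ne j$.
\end{defn}

Partition $[k]$ into sets $I$ and $J$, each of size at least $22$.
Let $F_I$ and $F_J$ be the corresponding free factors of $F$, and put $H_I=\saut(F_I)$ and $H_J=\saut(F_J)$.
For a subgroup $U\le F$, let $\widehat U$ be the subgroup generated by the conjugates $aUa^{-1}$ with $a\in\Sigma$.

The results of Section \ref{section transvections} apply to the splitting $(A\ast F_J)\ast F_I$, with $F_I$ as its free part.
For $B\le A\ast F_J$, write $\Lambda_I(B)$ for the resulting group, generated by $H_I$ and the $\rho_i(B)$ with $i\in I$.
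By \eqref{eq natural},
\begin{equation}\label{eq HJ}
h\,\Lambda_I(B)\,h^{-1}=\Lambda_I(h(B))\qquad\text{for }h\in H_J.
\end{equation}
Let $\Gamma_I=\langle\Lambda_I(\widehat{F_J}),H_J\rangle$. Define $\Gamma_J$ in the same way, with the roles of $I$ and $J$ exchanged.

\begin{lemma}\label{lemma block}
The group $\Gamma_I$ has property (T).
Let $I'\subseteq I$ and $J'\subseteq J$ have sizes $3$ and $2$ respectively, and let $K=\prod_{i\in I'}\rho_i(\widehat{F_{J'}})$.
Then $\theta(\Gamma_I;H_I\times H_J,K)\le2/5$.
\end{lemma}

\begin{proof}
The group $\widehat{F_J}$ is finitely generated and $H_J$-invariant.
So $\Lambda_I(\widehat{F_J})$ has property (T) by Theorem \ref{thm Lambda}, and is normal in $\Gamma_I$ by \eqref{eq HJ}.
The quotient is an image of $H_J$, so $\Gamma_I$ has property (T).

List the basis of $F_J$ as $y_1,\dots,y_\ell$, beginning with the two letters indexed by $J'$.
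For $U\le F_J$ let $Q_U$ be the projection onto the $\Lambda_I(\widehat U)$-invariant vectors, and write $Q_m$ for $Q_{\langle y_1,\dots,y_m\rangle}$.
Let $u$ be a unit vector which is fixed by $H_I\times H_J$ and orthogonal to $V^{\Gamma_I}$.
Then $Q_0u=u$. Also $Q_\ell u$ is $\Gamma_I$-invariant, so it is zero.
Hence the numbers $d_m=\|Q_{m-1}u\|^2-\|Q_mu\|^2$ have sum $1$.

Fix $m$ with $1\le m<\ell$. Let $U_1$, $U_2$, $U_3$ be generated by $y_1,\dots,y_{m-1}$ together with $y_m$, $y_{m+1}$, $y_my_{m+1}$ respectively.
Any two of these generate $\langle y_1,\dots,y_{m+1}\rangle$, and all three lie in one $H_J$-orbit.
Put $v_r=(Q_{U_r}-Q_{m+1})u$.
By \eqref{eq HJ} we have $\|v_r\|^2=d_{m+1}$, and by part 1 of Corollary \ref{cor two subgroups} we have $|\langle v_r,v_s\rangle|\le d_{m+1}/100$ for $r\ne s$.
So $v=v_1+v_2+v_3$ satisfies $\|v\|^2\le3.06\,d_{m+1}$.
Since $v$ lies in the range of $Q_{m-1}-Q_{m+1}$,
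\[(3d_{m+1})^2=\langle v,u\rangle^2\le3.06\,d_{m+1}\,(d_m+d_{m+1}).\]
It follows that $d_{m+1}\le0.52\,d_m$, and so $\|Q_2u\|^2=\sum_{m\ge3}d_m\le0.52^2$.

Finally, apply \eqref{eq theta} and Proposition \ref{prop uniform} to the group $\Lambda_I(\widehat{F_{J'}})$. This gives
\[\|P_Ku\|^2\le\|Q_2u\|^2+2^{-3}+\eta<\tfrac25.\qedhere\]
\end{proof}

\begin{thm}\label{thm E}
For $k\ge44$ and every finite $\Sigma\subseteq A$ containing $1$, the group $E_k(\Sigma)$ has property (T).
\end{thm}

\begin{proof}
Both $\Gamma_I$ and $\Gamma_J$ lie in $E_k(\Sigma)$ and contain $H_I\times H_J$.
Since $1\in\Sigma$, every Nielsen automorphism lies in one of them.
Every generator of $E_k(\Sigma)$ is conjugate into $\Gamma_I$ by a permutation in $H$.
Hence $E_k(\Sigma)=\langle\Gamma_I,\Gamma_J\rangle$.

Choose disjoint sets $I',I''\subseteq I$ of sizes $3,2$, and disjoint sets $J',J''\subseteq J$ of sizes $2,3$. The groups
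\[\prod_{i\in I'}\rho_i(\widehat{F_{J'}})\le\Gamma_I\qquad\text{and}\qquad\prod_{j\in J''}\rho_j(\widehat{F_{I''}})\le\Gamma_J\]
commute, as they fix $A$ and involve disjoint sets of basis elements.
By Lemma \ref{lemma block}, Proposition \ref{prop join} applies with $\theta\le4/5$.
\end{proof}

\subsection{Actions on Tuples}

\operatorthm

\begin{proof}
Let $A$ be free on $a_1,\dots,a_d$, and put $E_{k,d}=E_k(\{1,a_1,\dots,a_d\})$, with its defining generators.
This group has property (T) by Theorem \ref{thm E}.

The elements $ax_ia^{-1}$ with $a\in A$ and $i\in[k]$ freely generate the normal closure of $F$ in $A\ast F$.
Let $W$ be generated by those for which $a$ is a positive word, possibly empty.
Then $W$ is preserved by $E_{k,d}$, and is mapped into itself by each conjugation $y\mapsto a_lya_l^{-1}$.
These conjugations commute with $E_{k,d}$, because $E_{k,d}$ fixes $A$.
So $E_{k,d}$ acts on the right, by precomposition, on the set of homomorphisms $f:W\to N$ satisfying
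\[f(a_lya_l^{-1})=\alpha_l(f(y))\qquad\text{for all }y\in W\text{ and }1\le l\le d.\]
The map $f\mapsto(f(x_1),\dots,f(x_k))$ identifies this set with $N^k$, and the generators act as stated.
\end{proof}

\begin{rem}
Take $N$ to be the additive group of a finitely generated unital ring $R$, and the $\alpha_l$ to be the multiplications by its generators.
The group of permutations obtained is $EL_k(R)$, so we recover the theorem of \cite{EJ} in the range $k\ge44$.
\end{rem}

\uniformcor

\begin{proof}
Let $k=44$, $Q=F_{km}$ and $N=Q^m$.
Let $\alpha_1$ permute the coordinates of $N$ cyclically, and let $\alpha_2$ keep the first coordinate and kill the others.
The group $\aut(F_{km})$ acts faithfully by precomposition on $N^k=\operatorname{Hom}(F_{km},Q)$.
Each move in Theorem \ref{thm operators} is a product of Nielsen moves on the $km$ coordinates, which fall into $k$ blocks of size $m$.
We therefore obtain a homomorphism $E_{44,2}\to\saut(F_{km})$.

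For distinct $i,j,l$ and $a,b\in A$, relation \eqref{eq natural} gives
\begin{equation}\label{eq steinberg}
\rho_j(bx_lb^{-1})\,\rho_i(ax_ja^{-1})\,\rho_j(bx_lb^{-1})^{-1}=\rho_i(ax_ja^{-1})\,\rho_i\left(ab\,x_l\,(ab)^{-1}\right).
\end{equation}
So $E_{44,2}$ contains $\rho_i(ax_ja^{-1})$ for every positive word $a$ and all $i\ne j$.
Conjugating by $H$, it also contains $\lambda_i(ax_ja^{-1})$.
For suitable $p$ and $q$, the endomorphism $\alpha_1^p\alpha_2\alpha_1^q$ moves any chosen coordinate of $N$ to any chosen position and kills the rest.
Hence the image of our homomorphism contains every Nielsen automorphism whose two letters lie in different blocks.
The remaining Nielsen automorphisms are commutators of these, by the case $a=b=1$ of \eqref{eq steinberg} and its analogue for $\lambda_i$.
This proves the first statement.

Now write $r=44m+c$ with $m\ge1$ and $0\le c<44$. Let $\Gamma=\saut(F_r)$ and $L=\saut(F_{44m})\le\Gamma$.
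Let $S_0\subseteq L$ be the image of the generating set of $E_{44,2}$.
It has a Kazhdan constant $\kappa_0>0$ in $L$ which does not depend on $m$.
Let $S_1$ be the set of Nielsen automorphisms involving only $x_1$ and the last $c$ basis elements.
At most $8cr$ Nielsen automorphisms of $F_r$ lie outside $L$, and each of them is conjugate under $L$ to an element of $S_1$.
Thus $S_0\cup S_1$ generates $\Gamma$, and its size is bounded independently of $r$.

Suppose that each element of $S_0\cup S_1$ moves a vector $v$ by at most $\delta$, and let $u=P_Lv$.
Then $\|u-v\|\le\delta/\kappa_0$.
The Nielsen automorphisms in $L$ fix $u$, and the others move it by at most $(1+2/\kappa_0)\delta$.
By Theorem \ref{thm KKN} in rank $r$,
\[\|u-P_\Gamma u\|^2\le\frac{4cr}{0.046\,(r-2)}\left(1+\frac2{\kappa_0}\right)^2\delta^2.\]
So $\|v-P_\Gamma v\|$ is at most a constant multiple of $\delta$, where the constant does not depend on $r$.
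\end{proof}

\end{document}
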